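\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sfV}{\mathsf{V}}
\newcommand{\sfW}{\mathsf{W}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

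\begin{document}

\title[Scaling limit on the random Manhattan lattice]
{Scaling limit for the random walk in crossed random layers and on the randomly oriented Manhattan lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a random walk on $\Z^2$ in which every horizontal and every vertical line carries its own random conductance and centered random drift, so that each coordinate reads a random scenery along the other. The main example is the randomly oriented Manhattan lattice. We prove that the walk has a scaling limit on the scale $t^{2/3}$ predicted by Redner in 1989. The limit is a continuous process whose random environment consists of two Brownian motions, and it does not depend on the law of the lines. It follows that the mean square displacement is asymptotic to a universal constant times $t^{4/3}$. We also prove an elliptic Harnack inequality and a local limit theorem for the Green function, which decays like $|z|^{-1/2}$.
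\end{abstract}

\maketitle

\section{Introduction and main results}
In~\cite{DF1,DF2}, Deuschel and Fukushima studied a random walk whose jump rates are constant along a family of parallel lines, and found anomalous exponents for its heat kernel and Green function. Their analysis rests on a special feature of layered media. The motion across the layers is a simple random walk, independent of the environment, and the motion along the layers is governed by a random walk in random scenery. A positive scenery acts as a clock, which is the case treated in~\cite{DF1,DF2}. A centered scenery acts as a drift. This gives the model of Matheron and de Marsily~\cite{MM}, which is transient and whose scaling limit is described by the Kesten--Spitzer process~\cite{KS,CP,GL}.

This feature is lost when both the horizontal and the vertical lines are random, because then neither coordinate is autonomous. For conductances this is the line model considered in~\cite{DE}. For drifts it is the randomly oriented Manhattan lattice, for which Redner~\cite{Red} predicted displacements of order $t^{2/3}$; see also~\cite{BGKPR}. In this paper we obtain the analogue of the Kesten--Spitzer theorem for the latter model (Theorem~\ref{thm:limit}), the asymptotics of all moments of the displacement (Theorem~\ref{thm:moments}), and the asymptotics of the Green function (Theorem~\ref{thm:Green}). Behind these results is the fact that the walk forgets its own microscopic diffusivity (Theorem~\ref{thm:forget}).

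\subsection{Results for the displacement}
To the horizontal and vertical lines $l$ of $\Z^2$ we attach independent and identically distributed pairs $\omega=(a(l),b(l))_l$ with law $\P$. We assume that for some $a_*<\infty$,
\begin{equation}\label{eq:ass}
a_*^{-1}\le a(l)\le a_*,\qquad |b(l)|\le 2a(l),\qquad \E[b(l)]=0,\qquad \E[b(l)^2]=1.
\end{equation}
The last condition only fixes the unit of time. Along each of the two lines $l$ through its position, the random walk $((X_t)_{t\ge0},(P^\omega_z)_{z\in\Z^2})$ jumps in the positive direction at rate $a(l)+\frac12b(l)$ and in the negative direction at rate $a(l)-\frac12b(l)$. Its generator is denoted by $\cL$. The \emph{randomly oriented Manhattan lattice} is the case $a\equiv\frac12$, $b=\pm1$, in which each line can be traveled in only one direction. The following two results are known in that case.

\begin{thmx}[Ledger, T\'oth and Valk\'o~\cite{LTV}]\label{thm:LTV}
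For all small $\lambda>0$,
\[
C^{-1}\lambda^{-9/4}\le\int_0^\infty e^{-\lambda t}\,\E E^\omega_0\bigl[|X_t|^2\bigr]\dd t\le C\lambda^{-5/2}.
\]
\end{thmx}

\begin{thmx}[Bou-Rabee and Peres~\cite{BP}]\label{thm:BP}
The walk is transient $\P$-almost surely.
\end{thmx}

Theorem~\ref{thm:LTV} places the mean square displacement between $t^{5/4}$ and $t^{3/2}$ in an averaged sense, and the order $t^{4/3}$ is conjectured in~\cite{LTV}.

Define $V$ and $W$ on $\Z$ by $V(0)=W(0)=0$ and
\[
V(y)-V(y-1)=b(\Z\times\{y\}),\qquad W(x)-W(x-1)=b(\{x\}\times\Z),
\]
and interpolate linearly. The \emph{stream function} of the drift is $\psi(x,y)=V(y)-W(x)$. By Donsker's theorem, $\psi_n=n^{-1/2}\psi(n\,\cdot)$ converges in law, locally uniformly, to the additive Brownian motion
\[
\Psi(x,y)=\sfV(y)-\sfW(x),
\]
where $\sfV$ and $\sfW$ are independent two-sided standard Brownian motions. Let $X^{(n)}_t=n^{-1}X_{n^{3/2}t}$, viewed as an element of the Skorokhod space.

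\begin{theorem}\label{thm:limit}
There is a measurable map $\Psi\mapsto\mathbf P^\Psi$ into the probability measures on $C([0,\infty),\R^2)$ such that, for every law satisfying~\eqref{eq:ass},
\begin{equation}\label{eq:limit}
\bigl(\psi_n,\ P^\omega_0(X^{(n)}\in\cdot)\bigr)\longrightarrow\bigl(\Psi,\ \mathbf P^\Psi\bigr)
\end{equation}
in law as $n\to\infty$. Almost surely, $\mathbf P^\Psi$ has no atoms. Under the annealed law, $X^{(n)}$ converges to a continuous process $Z$ with unbounded paths, which has stationary increments and is self-similar with index $2/3$.
\end{theorem}

\begin{theorem}\label{thm:moments}
For every $p>0$ there is $\mathsf c_p\in(0,\infty)$ such that, for every law satisfying~\eqref{eq:ass},
\begin{equation}
\E E^\omega_0\bigl[|X_t|^p\bigr]=(\mathsf c_p+o(1))\,t^{2p/3}\quad\text{as }t\to\infty.
\end{equation}
\end{theorem}

\begin{remark}
The martingale part of $X^{(n)}$ tends to zero, so that $Z$ formally solves the ordinary differential equation $\dot Z^1=\sfV'(Z^2)$, $\dot Z^2=\sfW'(Z^1)$ with two spatial white noises. The absence of atoms says that $Z$ nevertheless remains random when these noises are given.
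\end{remark}

\subsection{Results for the Green function and the resolvent}
Let $g^\omega(z,z')=\int_0^\infty P^\omega_z(X_t=z')\dd t$. The next result contains Theorem~\ref{thm:BP}, which is not used in its proof.

\begin{theorem}\label{thm:Green}
Almost surely, the expected occupation measure of $\mathbf P^\Psi$ has a continuous and strictly positive density $\mathbf g^\Psi$ on $\R^2\setminus\{0\}$. Jointly with~\eqref{eq:limit},
\begin{equation}
n^{1/2}g^\omega(0,\lfloor nz\rfloor)\longrightarrow\mathbf g^\Psi(z)
\end{equation}
in law, locally uniformly in $z\in\R^2\setminus\{0\}$.
\end{theorem}

The pointwise statement relies on an elliptic Harnack inequality (Proposition~\ref{prop:Harnack}). Recall that this inequality can fail in the layered model of~\cite{DF2}.

Let us explain where the convergence comes from. For $K\ge1$ put $\cL_K=\cL+(K-1)\Delta$, where $\Delta$ is the discrete Laplacian. This amounts to adding $K-1$ to all the conductances. When $K=\nu\sqrt n$ with $\nu$ fixed, the operator $n^{3/2}\cL_K$ approximates $\nu\Delta+\sfV'(y)\partial_x+\sfW'(x)\partial_y$ for elementary reasons. Our main task is to show that raising $K$ from $1$ to $\nu\sqrt n$ has almost no effect if $\nu$ is small.

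\begin{theorem}\label{thm:forget}
Repeat $n$ consecutive horizontal and $n$ consecutive vertical lines periodically, and let $R_K=(\lambda-n^{3/2}\cL_K)^{-1}$ act on $\ell^2((\Z/n\Z)^2)$. There is $c>0$ such that for all $\lambda>0$ and $1\le K\le\sqrt n$,
\begin{equation}
\E\bigl[\|R_K-R_1\|_{\ell^2\to\ell^2}\bigr]\le C_\lambda\bigl(K/\sqrt n\bigr)^c .
\end{equation}
\end{theorem}

We compare these results with recent work. Armstrong, Bou-Rabee and Kuusi~\cite{ABK} proved power-law superdiffusion and anomalous regularization for diffusions in self-similar incompressible flows, by a renormalization that requires the Hurst exponent of the stream matrix to be small. Here that exponent is $1/2$ and there is no small parameter. Proposition~\ref{prop:Poincare} below is an anomalous regularization estimate in their sense, but it is derived from the geometry of the level sets of $\Psi$. Our argument is planar; for the three-dimensional lattice we refer to~\cite{LTV,Ngu}.

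\begin{remark}
We do not identify the law of $Z_1$, which Redner predicted to be non-Gaussian, and we do not prove a local limit theorem for the heat kernel. Heavy-tailed drifts are also left open.
\end{remark}

\subsection{Notation convention}
The letters $c$ and $C$ stand for positive constants that depend at most on the law of $(a(l),b(l))$ and need not be the same at each appearance. Further dependence is shown by subscripts. A \emph{face} is a unit square of the lattice. A \emph{box} is a closed square with corners in $\Z^2$ whose side is a power of two, at least $2$. The sides of boxes $Q,Q'$ are always denoted by $r,r'$. The square concentric with $Q$ with side $tr$ is $tQ$, and we assume $r\ge8$ when this is used. In sums over the edges of a lattice square, the edges on its boundary have weight $\frac12$, so that such sums are additive over partitions. The norm $\|\cdot\|_{p,Q}$ is the $\ell^p$ norm over the interior vertices of $Q$. Finally, $\Lambda(\phi)$ is the H\"older seminorm of $\phi$ with exponent $2/5$.

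\section{Overview of the paper}
The proofs are built on one fact, which is used twice: a moderately regular function that is nearly conserved by the drift must be nearly constant.

In Section~\ref{sec:prelim} we collect deterministic bounds in terms of a fractional Sobolev seminorm whose order $\beta$ is slightly less than $3/4$.

In Section~\ref{sec:contours} we show that disjoint long curves along which $\Psi$ is nearly constant have to crowd together. The lower bound on their length adapts the tortuosity argument of Aizenman and Burchard~\cite{AB}. The upper bound on the area they occupy is a two-dimensional version of the argument of Angel, Balka and Peres~\cite{ABP} for increasing subsequences of random walks. On the lattice such curves are the contours of corner percolation, studied by Pete~\cite{Pete}. Section~\ref{sec:good} transfers the result to $\psi$ and shows that failures at different scales are nearly independent.

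Section~\ref{sec:rigid} proves the fact stated above. If $f$ is nearly conserved, then $\psi$ is nearly constant along the level curves of $f$, and their crowding is incompatible with regularity of order $\beta$. Level sets were used for planar transport equations by Alberti, Bianchini and Crippa~\cite{ABC}, and a related rigidity of H\"older maps is due to Z\"ust~\cite{Zust}.

The first application, in Section~\ref{sec:regularity}, is a Poincar\'e inequality with effective diffusivity $\sqrt r$ at scale $r$. It leads to the Harnack inequality and to exit time estimates.

The second application, in Section~\ref{sec:forget}, is Theorem~\ref{thm:forget}. The derivative of $R_K$ in $K$ pairs the gradient of a solution $u$ for $\cL$ with that of a solution $v$ for the adjoint $\cL^*$. If $u$ and $v$ had the same energy measure in a box, then both $u+v$ and $u-v$ would be conserved by the drift, hence constant. The two energy measures therefore differ at most scales. As in Kakutani's theorem~\cite{Kak}, their Hellinger affinity then decays exponentially in the number of scales.

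Sections~\ref{sec:limit} and~\ref{sec:Green} deduce Theorems~\ref{thm:limit}, \ref{thm:moments} and~\ref{thm:Green}.

\section{Bounds along lines}\label{sec:prelim}
Until the end of Section~\ref{sec:forget}, $K\ge1$ is arbitrary, we write $\cL$ for $\cL_K$, and no constant depends on $K$. For an edge $e$ on the line $l$, put $a_e=a(l)+K-1$ and $b_e=b(l)$, so that $cK\le a_e\le CK$. Let $\nabla_ef$ be the increment of $f$ along $e$ in the positive direction, and let $\bar f_e$ be the mean of its values at the two endpoints. Then $\cL=S+A$ and $\cL^*=S-A$, where
\begin{equation}\label{eq:SA}
\begin{split}
\langle Sf,\varphi\rangle&=-\sum_ea_e\nabla_ef\,\nabla_e\varphi,\\
\langle Af,\varphi\rangle&=\sum_eb_e\bar\varphi_e\nabla_ef=-\sum_eb_e\bar f_e\nabla_e\varphi .
\end{split}
\end{equation}
All our estimates hold for $\cL^*$ as well, since it corresponds to $-\psi$. We call $f$ harmonic (subharmonic) in $Q$ if $\cL f=0$ ($\cL f\ge0$) at the interior vertices of $Q$. We set
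\[
\mu_f(Q)=\sum_{e\subset Q}a_e(\nabla_ef)^2,\qquad D_r=\sqrt r+K .
\]
If $z_0$ is the lower left corner of $Q$, we put $\psi_Q(z)=r^{-1/2}(\psi(z_0+rz)-\psi(z_0))$ for $z\in[0,1]^2$.

Let $\kappa\in(0,\frac1{100})$ be the absolute constant of Proposition~\ref{prop:contours} below, and let $\beta=\frac34-\frac\kappa4$. Let $\cD(Q)$ be the family of boxes $Q'\subset Q$ whose corners lie in $z_0+\frac{r'}2\Z^2$. Writing $\Var_{Q'}$ for the variance under the uniform law on the vertices of $Q'$, we define
\begin{equation}
[f]_Q^2=\sum_{Q'\in\cD(Q)}(r'/r)^{2-2\beta}\Var_{Q'}f .
\end{equation}
We extend functions from the vertices to the plane by cutting each face along a diagonal and interpolating linearly. The variance of the extension on a box is comparable to the discrete one. For a horizontal or vertical segment $I\subset Q$, \emph{with lengths measured in units of $r$}, let
\[
[f]_I^2=\int_I\int_I\frac{|f(s)-f(t)|^2}{|s-t|^{1+2\beta}}\dd s\dd t .
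\]
We write $\int\cdot\dd l$ for the integral, in the same units, over all horizontal and vertical segments $l$ that cross $Q$.

\begin{lemma}\label{lem:lines}
We have
\begin{equation}\label{eq:slices}
\sum_{e\subset Q}(\nabla_ef)^2\le Cr^{2-2\beta}[f]_Q^2,\qquad \int[f]_l^2\dd l\le C[f]_Q^2 .
\end{equation}
For Lipschitz functions $f,\phi$ on a segment $I$ and $s_0\in I$,
\begin{align}
\osc_If&\le C|I|^{\beta-1/2}[f]_I,\label{eq:Morrey}\\
\Bigl|\int_I(f-f(s_0))\dd\phi\Bigr|&\le C\Lambda(\phi)|I|^{\beta-1/10}[f]_I.\label{eq:Young}
\end{align}
\end{lemma}

\begin{proof}
The first bound comes from the terms with $r'=2$. Two points of $Q$ at distance at most $r'/2$ lie in a common member of $\cD(Q)$ of side $r'$. Hence, after scaling $Q$ to the unit square,
\[
\iint|f(z)-f(z')|^2|z-z'|^{-2-2\beta}\dd z\dd z'\le C[f]_Q^2,
\]
where pairs closer than one lattice spacing are handled by the first bound. To get the second bound, compare the values at two points of $l$ at distance $t$ with the value at a third point, and average the third point over the part of the square within distance $t$ of the first.

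The last two bounds are versions of the inequalities of Morrey and Young. Let $f_k$ be the average of $f$ on each of the $2^k$ equal subintervals of $I$. Then $\|f_{k+1}-f_k\|_{L^2(I)}\le C(2^{-k}|I|)^\beta[f]_I$. Therefore $\|f_{k+1}-f_k\|_\infty\le C(2^{-k}|I|)^{\beta-1/2}[f]_I$, and by the Cauchy--Schwarz inequality
\[
\Bigl|\int_I(f_{k+1}-f_k)\dd\phi\Bigr|\le C\Lambda(\phi)2^{-k(\beta-3/5)}|I|^{\beta-1/10}[f]_I .
\]
It remains to sum over $k$.
\end{proof}

\begin{lemma}\label{lem:max}
Let $w$ be subharmonic in $Q$. Every vertex $z\in Q$ is joined to $\partial Q$ by a lattice path on which $w\ge w(z)$. If $w\ge0$, then for $0<s<\frac12$,
\begin{equation}\label{eq:sup}
\max_{\frac34Q}w\le Cs^{-1}r^{-2}\sum_{z\in Q}w(z)+Cs^{\beta-1/2}[w]_Q .
\end{equation}
\end{lemma}

\begin{proof}
On each line one of the two jump rates is at least $a_e$, so the walk leaves every finite set. If the component of $z$ in $\{w\ge w(z)\}$ did not reach $\partial Q$, the submartingale $w(X_t)$ would be smaller than $w(z)$ at the exit time from that component, which is impossible. The path from a maximum point in $\frac34Q$ meets $\partial(tQ)$ for every $t\in(\frac34,1)$. Apply~\eqref{eq:Morrey} on a segment of length $s$ in $\partial(tQ)$ containing the meeting point, average over $t$, and use~\eqref{eq:slices}.
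\end{proof}

\begin{lemma}\label{lem:flux}
If $w$ is subharmonic in $Q$, then
\[
\sum_{z\in\frac12Q}\cL w(z)\le C(1+\Lambda(\psi_Q))D_r[w]_Q .
\]
\end{lemma}

\begin{proof}
We may assume that $w$ has mean zero on $Q$. Let $\zeta\ge0$ be equal to one on $\frac12Q$ and supported in the interior of $Q$, with $|\nabla\zeta|\le C/r$ and $|\nabla^2\zeta|\le C/r^2$. It suffices to bound $\langle\cL w,\zeta\rangle$. As $a_e$ is constant along lines, $|S\zeta|\le CKr^{-2}$, and so $|\langle Sw,\zeta\rangle|\le CK[w]_Q$. By~\eqref{eq:SA} and~\eqref{eq:slices}, $-\langle Aw,\zeta\rangle$ differs from
\[
\iint w\,\partial_x\zeta\dd V(y)\dd x+\iint w\,\partial_y\zeta\dd W(x)\dd y
\]
by at most $Cr^{-1}\sum_e|\nabla_ew|+Cr^{-2}\sum_z|w(z)|\le Cr^{1-\beta}[w]_Q$. Applying~\eqref{eq:Young} to the inner integrals and then~\eqref{eq:slices}, we bound the last display by $C\Lambda(\psi_Q)\sqrt r\,[w]_Q$.
\end{proof}

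\section{Contours of the additive Brownian motion}\label{sec:contours}
From now on $m$ is a power of two. The \emph{cells} are the $m^2$ closed dyadic squares of side $1/m$ in $[0,1]^2$. An \emph{$m$-contour} of a continuous function $\phi$ on $[0,1]^2$ is a simple polygonal arc of diameter at least $1/\log m$ on which $\osc\phi<m^{-1/2}$. We call $\phi$ \emph{$m$-rigid} if every finite non-empty family $\cF$ of pairwise disjoint $m$-contours satisfies
\begin{equation}\label{eq:rigid}
\sum_{\text{cells }B}\Bigl(\frac{\#\{\Gamma\in\cF\colon\Gamma\cap B\neq\emptyset\}}{\#\cF}\Bigr)^2\ge m^{1/2+\kappa}.
\end{equation}
An event has \emph{overwhelming probability} if for every $p$ it fails with probability at most $C_pm^{-p}$.

\begin{proposition}\label{prop:contours}
There is $\kappa\in(0,\frac1{100})$ such that, with overwhelming probability, every continuous $\phi$ with $\osc_{[0,1]^2}(\phi-\Psi)\le5m^{-1/2}$ is $m$-rigid.
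\end{proposition}

\subsection{Lower bound on the length}
\begin{lemma}\label{lem:short}
There is $\kappa_0\in(0,\frac1{10})$ such that for all large $s=2^N$, the following holds with probability at least $1-s^{-3}$. Every path in $[0,1]^2$ whose endpoints are at distance at least $\frac14$, and on which $\osc\Psi\le1/s$, has length greater than $s^{\kappa_0}$.
\end{lemma}

\begin{proof}
We show that a short path contains approximate arithmetic progressions at many scales around one point, and that a level set is unlikely to do so. Let $\epsilon>0$ be small. The constants $c,C$ in this proof do not depend on $\epsilon$.

Suppose that $\gamma_0$ is a path violating the assertion. Cut $\gamma_i$ into $20$ pieces of equal length, and let $\gamma_{i+1}$ be a piece whose endpoints are farthest apart. Let $d_i$ be the distance between the endpoints of $\gamma_i$. Then $q_i=20^id_i$ is non-decreasing and lies in $[\frac14,s^{\kappa_0}]$. Put $J=\lfloor N/5\rfloor$, so that $d_i\ge1/s$ for $i\le J$. Call $i<J$ \emph{straight} if
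\[
q_{i'}\le(1+\epsilon^2)^{i'-i}q_i\quad\text{for all }i<i'\le J .
\]
The other indices can be covered greedily by disjoint intervals $[i,i')$ for which this inequality fails. Their number is thus at most $\log(4s^{\kappa_0})/\log(1+\epsilon^2)$. If $\kappa_0$ is small depending on $\epsilon$, at least $N/6$ indices are straight.

Let $z^*=(x^*,y^*)$ be a point of $s^{-1}\Z^2$ nearest to an endpoint of $\gamma_J$, and let $i$ be straight. Since $d_{i'}\le10^{i-i'}d_i$ for $i\le i'\le J$, the $21$ division points of $\gamma_i$ lie within $Cd_i$ of $z^*$. For the same reason, the integer $j\in[0,N]$ with $2^{-j}\le d_i<2^{1-j}$ is different for different straight $i$. The $20$ chords of the pieces add up to a vector $w$ of length $d_i$, and each has length at most $(1+\epsilon^2)d_i/20$. Expanding the square shows that each is within $C\epsilon d_i$ of $w/20$.

Let $\Lambda_j$ be $2^{j/10}$ times the sum of the H\"older seminorms of $\sfV$ and $\sfW$ on the intervals of radius $C2^{-j}$ around $y^*$ and $x^*$. For fixed $z^*$ we have $\Lambda_j\le\Lambda_j'+2^{-1/10}\Lambda_{j+1}$, where $\Lambda'_j$ is the corresponding sum over the four intervals removed in passing from $j$ to $j+1$. The $\Lambda_j'$ are independent and identically distributed, and they and $\Lambda_{N+1}$ have Gaussian tails. Hence $\sum_{j\le N}\Lambda_j\le CN$ except with probability $s^{-6}$. In that case $\Lambda_j\le C$ for at least $N/12$ of the above $j$. For each of them, rounding gives $z,w\in\epsilon2^{-j}\Z^2$ such that $|z-z^*|\le C2^{-j}$, $2^{-j}/40\le|w|\le2^{-j}$, and
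\begin{equation}\label{eq:AP}
|\Psi(z+kw)-\Psi(z+(k-1)w)|\le C\epsilon^{2/5}2^{-j/2},\qquad 1\le k\le20 .
\end{equation}

By symmetry we may suppose that $|w_1|\ge|w_2|$ for at least $N/24$ values of $j$. At least $16$ of the steps in~\eqref{eq:AP} have horizontal projections at distance at least $|w_1|$ from $x^*$. Let $E_j$ be the event that, for some $z,w$ as above, \eqref{eq:AP} holds for all such steps. Given $\sfV$, it has probability at most $C\epsilon^{-4}\epsilon^{32/5}\le C\epsilon^2$, and it depends only on the increments of $\sfW$ within $\{c2^{-j}\le|x-x^*|\le C2^{-j}\}$. These events are thus conditionally independent when their indices are at least $C$ apart. The probability that $N/24$ of them occur is at most $2^{N+1}(C\epsilon^2)^{cN}$, which is less than $s^{-6}$ for small $\epsilon$. A union bound over $z^*$ completes the proof.
\end{proof}

In the rest of this section, $\lesssim$ denotes an inequality up to a factor $(\log m)^C$. With overwhelming probability the following two properties hold. First, for every interval $I\subset[0,1]$ with $|I|\ge1/m$,
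\begin{equation}\label{eq:modulus}
|I|^{1/2}\lesssim\osc_I\sfV\lesssim|I|^{1/2},\qquad |I|^{1/2}\lesssim\osc_I\sfW\lesssim|I|^{1/2}.
\end{equation}
Second, for dyadic $1/m\le\rho'\le\rho\le1$, every dyadic interval $I\subset[0,1]$ of length $\rho$ and every $h\in\R$,
\begin{equation}\label{eq:loctime}
\#\{x\in I\cap\rho'\Z\colon|\sfW(x)-h|\le\sqrt{\rho'}\}\lesssim(\rho/\rho')^{1/2}.
\end{equation}
Indeed, \eqref{eq:modulus} follows from the Gaussian tail and small ball bounds. The count in~\eqref{eq:loctime} has mean at most $C(\rho/\rho')^{1/2}$ from any starting point, and hence an exponential tail on that scale by the Markov property. In both cases a union bound over polynomially many intervals and levels suffices.

\begin{lemma}\label{lem:length}
Let $\kappa=\kappa_0/10$. With overwhelming probability, every arc in $[0,1]^2$ of diameter at least $1/(4\log m)$ on which $\osc\Psi\le6m^{-1/2}$ meets at least $m^{1+2\kappa}$ cells.
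\end{lemma}

\begin{proof}
Let $s$ be the largest power of two not exceeding $m^{1/4}$. Consider the squares of side $1/s$ in $[0,1]^2$ with corners in $(2s)^{-1}\Z^2$. Call such a square \emph{failing} if the conclusion of Lemma~\ref{lem:short} fails in it after Brownian scaling. Squares with disjoint horizontal projections and disjoint vertical projections fail independently. The probability that there are $\lceil\log m\rceil$ such failing squares is at most $(4/s)^{\log m}$. Otherwise, by taking a maximal family, we can cover all failing squares by at most $\log m$ horizontal and $\log m$ vertical strips of width $3/s$.

Suppose that the arc meets $\ell$ cells. Joining centers of cells gives a path of length at most $2\ell/m$ and diameter $\gtrsim1$, on which $\osc\Psi\lesssim m^{-1/2}$. By~\eqref{eq:modulus}, both projections of any subpath of diameter $\gtrsim1$ have length $\gtrsim1$. We can therefore pass to a subpath of diameter $\gtrsim1$ avoiding the horizontal strips, and then to one that also avoids the vertical strips. Cut it each time it has moved by $1/(4s)$ in the maximum norm. This gives $\gtrsim s$ pieces, each contained in a square that is not failing. Since $s^{3/2}\le m^{3/8}$, the scaled oscillation of $\Psi$ on a piece is at most $1/s$, so each piece has length at least $s^{\kappa_0-1}$. Thus $\ell\gtrsim m^{1+\kappa_0/4}$.
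\end{proof}

\subsection{Upper bound on the occupied area}
\begin{proof}[Proof of Proposition~\ref{prop:contours}]
Let $\cF$ be a family of disjoint $m$-contours of $\phi$, so that $\osc\Psi\le6m^{-1/2}$ on each of them. We show that the left-hand side of~\eqref{eq:rigid} is $\gtrsim m^{1/2+3\kappa/2}$. To this end we may pass to subarcs, and finitely many times to a subfamily of proportion $\gtrsim1$.

By symmetry and the pigeonhole principle, we may assume that all the arcs lie in one horizontal strip $\R\times I$ with $|I|=1/(4\log m)$ and join its two sides. Number them $\Gamma_1,\Gamma_2,\dots$ from left to right, and let $[p_i,q_i]$ be their horizontal projections. Both $p_i$ and $q_i$ are non-decreasing in $i$. Put
\[
h_i=\max_I\sfV-\max_{[p_i,q_i]}\sfW .
\]
Evaluating $\Psi$ at points of $\Gamma_i$ where either maximum is attained shows that $h_i\in\Psi(\Gamma_i)$. By~\eqref{eq:modulus} we have $q_i-p_i\gtrsim1$, so we may assume that all the projections contain a common point $x_0$. We may also assume that the maximum of $\sfW$ is attained on the same side of $x_0$ for all $i$. Then \emph{$h_i$ is monotone in $i$}, and $\sum_i|h_{i+1}-h_i|\lesssim1$. Finally we may assume that each arc meets between $\ell$ and $2\ell$ cells, where $\ell\ge m^{1+2\kappa}$ by Lemma~\ref{lem:length}.

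Let $\rho\in[1/m,1]$ be dyadic. Being connected, each arc meets at most $C\ell/(\rho m)$ dyadic squares of side $\rho$. The indices of the arcs meeting such a square $B$ form an interval, because each arc separates the strip. Let $d(B)$ be the oscillation of $h_i$ over this interval. Then
\[
\sum_Bd(B)\le C\frac{\ell}{\rho m}\sum_i|h_{i+1}-h_i|\lesssim\frac\ell{\rho m}.
\]
For dyadic $\rho'\in[1/m,\rho]$, we apply~\eqref{eq:modulus} and~\eqref{eq:loctime} in each row. It follows that the arcs meet $\lesssim(\rho/\rho')^{3/2}(1+d(B)/\sqrt{\rho'})$ of the subsquares of $B$ of side $\rho'$. If $n(\rho)$ is the number of squares of side $\rho$ met by at least one arc, we obtain
\[
(\rho')^{3/2}n(\rho')\lesssim\rho^{3/2}n(\rho)+(\rho/\rho')^{1/2}\ell/m .
\]
We go from $\rho=1$ to $\rho=1/m$ in a bounded number of steps with $\rho/\rho'\le m^\kappa$, and find $n(1/m)\lesssim m^{1/2+\kappa/2}\ell$. By the Cauchy--Schwarz inequality, the left-hand side of~\eqref{eq:rigid} is $\gtrsim\ell^2/n(1/m)\gtrsim m^{1/2+3\kappa/2}$.
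\end{proof}

\section{Good boxes}\label{sec:good}
A function $\phi$ on $[0,1]^2$ is \emph{$m$-good} if it is $m$-rigid and $\Lambda(\phi)\le m$. By convention no function is $1$-good. Let $Y_Q$ be twice the largest $m\le\sqrt r$ for which $\psi_Q$ is not $m$-good. Thus $\psi_Q$ is $m$-good whenever $Y_Q\le m\le\sqrt r$. Since $\Lambda(\psi_Q)\le C\sqrt r$, we always have $\Lambda(\psi_Q)\le CY_Q$. With $\alpha=10^4/\kappa$, we define
\begin{equation}\label{eq:Theta}
\Theta_Q=\max_{Q'\in\cD(Q)}(r'/r)^{1/\alpha}\,Y_{Q'} .
\end{equation}
Note that $\Theta_{Q'}\le(r/r')^{1/\alpha}\Theta_Q$ for $Q'\in\cD(Q)$. In Sections~\ref{sec:regularity} and~\ref{sec:forget}, the randomness of the environment enters only through the next proposition.

\begin{proposition}\label{prop:good}
\begin{enumerate}[leftmargin=24pt,label=\textup{(\roman*)}]
\item For every $p$, we have $\sup_Q\E[\Theta_Q^p]<\infty$.
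\item For every $\epsilon>0$ there is $L$ such that any finite family $\cS$ of boxes with distinct sides satisfies
\[
\P(\Theta_Q>L\text{ for all }Q\in\cS)\le\epsilon^{\#\cS}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal N_m(t)$ be the set of $\phi$ such that $\Lambda(\phi-\phi')<t/m$ for some $\phi'$ that is not $m$-good. By Hoeffding's inequality and chaining, $\Lambda(\psi_Q)$ has Gaussian tails uniformly in $Q$. By~\cite{KMT}, the first $r$ partial sums of the drifts can be coupled with a Brownian motion so that their maximal distance exceeds $C\log r+t$ with probability at most $Ce^{-ct}$. Hence we can arrange $\|\psi_Q-\Psi\|_\infty\le r^{-1/4}$ except with probability $Ce^{-cr^{1/4}}$. Proposition~\ref{prop:contours} now gives
\begin{equation}\label{eq:notgood}
\P(\psi_Q\in\mathcal N_m(2))\le C_pm^{-p}\quad\text{for all }p\text{ and }m\le\sqrt r .
\end{equation}
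Thus $Y_Q$ has uniformly bounded moments. As $\cD(Q)$ has at most $4(r/r')^2$ members of side $r'$, (i) follows.

For (ii), let $L$ be large and suppose that $\Theta_Q>L$ for all $Q\in\cS$. Each $Q\in\cS$ has a witness $Q'\in\cD(Q)$ with $Y_{Q'}=2m$, $m>L/2$ and $r/r'\le m^\alpha$. Apply the Vitali covering lemma, on the logarithmic scale, to the intervals $[r'm^{-\alpha},r'm^{\alpha}]$. We get witnesses $Q_1,\dots,Q_q$ with sides $r_1<\dots<r_q$ and $Y_{Q_i}=2m_i$ such that
\begin{equation}\label{eq:Vitali}
r_i/r_k\le(m_i\cdots m_k)^{-\alpha}\quad(i<k),\qquad m_1\cdots m_q\ge2^{\#\cS/(7\alpha)}.
\end{equation}

Now fix deterministic $Q_i$ and $m_i\le\sqrt{r_i}$ with these properties. Let $\phi_k$ be obtained from $\psi_{Q_k}$ by setting to zero all the drifts that enter $\psi_{Q_1},\dots,\psi_{Q_{k-1}}$. The $\phi_k$ are independent. Removing longer intervals from an interval leaves an interval, so the deleted drifts in each direction split into disjoint intervals, one inside the projection of each $Q_i$. Consequently
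\[
\Lambda(\psi_{Q_k}-\phi_k)\le2\sum_{i<k}(r_i/r_k)^{1/10}\Lambda(\psi_{Q_i})\le2\sum_{i<k}(m_i\cdots m_k)^{-3}\Lambda(\psi_{Q_i}).
\]
If $Y_{Q_i}=2m_i$ for all $i$, the right-hand side is less than $1/m_k$, and so $\phi_k\in\mathcal N_{m_k}(1)$ for all $k$. Without any conditioning, the right-hand side has $L^p$ norm at most $C_pm_k^{-3}$. Together with~\eqref{eq:notgood}, this gives $\P(\phi_k\in\mathcal N_{m_k}(1))\le C_pm_k^{-p}$. By independence and~\eqref{eq:Vitali},
\[
\P(Y_{Q_i}=2m_i\text{ for all }i)\le2^{-p\#\cS/(14\alpha)}\prod_kC_pm_k^{-p/2}.
\]
There are $2^{\#\cS}$ subfamilies of $\cS$, and at most $Cm^{2\alpha}$ possible witnesses for given $Q$ and $m$. To conclude, choose $p$ large, and then $L$ so large that $\sum_{m>L/2}CC_pm^{2\alpha-p/2}\le1$.
\end{proof}

\section{Functions nearly conserved by the drift}\label{sec:rigid}
Let $f$ and $h$ be functions on the vertices of a box $Q$, and $j$ a function on its edges, such that
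\begin{equation}\label{eq:transport}
\langle Af,\varphi\rangle=\langle h,\varphi\rangle+\sum_ej_e\nabla_e\varphi
\end{equation}
for all $\varphi$ supported on the interior vertices. Let $\cB$ be a partition of $Q$ into boxes of side $r'$. We put
\[
\rho_e=|\nabla_ef|+|j_e|,\qquad \varepsilon=1\wedge\Bigl(\frac{r'}r+\max_{B\in\cB}\osc_Bf\Bigr),
\]
and measure the failure of conservation by
\begin{equation}\label{eq:defect}
\delta=\frac1{\sqrt r}\Bigl(\|h\|_{1,Q}+\frac1r\sum_{e\subset Q}\rho_e+\sum_{B\in\cB}\Bigl|\sum_{e\subset B}j_e\nabla_ef\Bigr|+\varepsilon\sum_{e\subset Q}\rho_e|\nabla_ef|\Bigr).
\end{equation}
The third term allows cancellation inside each $B$, which will be essential in Section~\ref{sec:forget}.

\begin{proposition}\label{prop:rigid}
For every $\theta\in(0,1)$ there is $m_\theta$ with the following property. If $\psi_Q$ is $m$-good for some $m\ge m_\theta$, and if $[f]_Q\le1$ and $\delta\le m^{-400}$, then $\Var_Qf\le\theta$.
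\end{proposition}

\begin{proof}
Suppose that $\Var_Qf>\theta$. We construct a family of $m$-contours of $\psi_Q$ that violates~\eqref{eq:rigid}. Lengths are measured in units of $r$. We set $M=m^5$ and $N=m^{100}$, and take $m$ large depending on $\theta$.
\medskip

\noindent\underline{Level curves}: The variance on the square is at most the integral of the variances on the segments $l$. By~\eqref{eq:slices} there is therefore an $l$ with $\osc_lf\ge c\sqrt\theta\,(1+[f]_l)$. By~\eqref{eq:Morrey}, it contains segments $J_0,J_1$ of length $3/\log m$ with $\min_{J_1}f-\max_{J_0}f\ge c\sqrt\theta$. In this gap choose levels $c_0<\dots<c_N$, none of which is the value at a vertex, with constant spacing $\sigma=c\sqrt\theta/N\in[m^{-101},1]$.

By a \emph{curve} we mean a simple polygonal loop in the interior of $Q$, or a simple polygonal arc in $Q$ that meets $\partial Q$ exactly at its endpoints. Each set $\{f=c_i\}$ is a finite disjoint union of curves. If $f<c_i$ on one connected set and $f>c_i$ on another, then one of these curves separates the two sets in $Q$, since a generic path between them crosses the level an odd number of times. Choose $\Gamma_0\subset\{f=c_0\}$ separating $J_0$ from $J_1$, and inductively $\Gamma_i\subset\{f=c_i\}$ separating $\Gamma_{i-1}$ from $J_1$. These curves separate $J_0$ from $J_1$ and are nested. Hence the regions $G_i$ strictly between $\Gamma_{i-1}$ and $\Gamma_i$ are disjoint. Note also that any curve separating $J_0$ from $J_1$ has diameter at least $1/\log m$.
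\medskip

\noindent\underline{The grid}: Lay over $Q$ a square grid of mesh $1/M$ with a uniformly random shift. By~\eqref{eq:slices} and Markov's inequality, we can fix a shift, in general position with respect to the lattice and the $\Gamma_i$, such that
\begin{equation}\label{eq:grid}
\begin{gathered}
\sum_{l\subset\text{grid}}[f]_l^2\le CM,\qquad
\sum_{e\text{ on a face meeting the grid}}\rho_e\le CM\delta\sqrt r,\\
\sum_{B\in\cB\text{ meeting the grid}}\ \sum_{e\subset B}\rho_e|\nabla_ef|\le CM\delta\sqrt r .
\end{gathered}
\end{equation}
The \emph{nodes} are the points where grid lines meet each other or $\partial Q$. The \emph{cuts} of $G_i$ are the components of its intersection with the grid. There are at most $(M+2)^2$ nodes, and the grid has length $2M$. Hence for at least half of the indices $i$, the closure of $G_i$ contains no node, and each of its cuts is a segment $I$ with
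\begin{equation}\label{eq:cuts}
|I|\le CM/N,\qquad[f]_I^2\le CM/N .
\end{equation}
We keep only these indices. Call a cut \emph{traversing} if it joins $\Gamma_{i-1}$ to $\Gamma_i$. The set $Q\setminus G_i$ has two components, and attaching the non-traversing cuts to them leaves two disjoint connected compact sets. Let $\gamma_i$ be a curve separating these two sets; it can be found in a level set of a piecewise linear function that equals $0$ on one and $1$ on the other. Then $\gamma_i\subset G_i$, its diameter is at least $1/\log m$, and it meets the grid only in traversing cuts.
\medskip

\noindent\underline{Conservation of flux}: Let $\Phi$ be a smooth function equal to $0$ below $c_{i-1}+\sigma/3$ and to $1$ above $c_i-\sigma/3$, with $|\Phi^{(k)}|\le C\sigma^{-k}$ for $k\le3$. Put $\chi=\Phi(f)$ and $\chi'=\Phi'(f)$. Let $I,I'$ be two traversing cuts of $G_i$, oriented from $\Gamma_{i-1}$ to $\Gamma_i$. We claim that
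\begin{equation}\label{eq:conserved}
\Bigl|\int_I\psi\dd\chi-\int_{I'}\psi\dd\chi\Bigr|\le CM\sigma^{-3}\delta\sqrt r .
\end{equation}
Call a quantity negligible if it obeys this bound. Together with arcs of $\Gamma_{i-1}$ and $\Gamma_i$, the two cuts bound a Jordan domain $U\subset Q$. Let $\varphi=1_U$. Testing~\eqref{eq:transport} with $\chi'\varphi$ and using~\eqref{eq:SA}, we get
\begin{equation}\label{eq:chain}
\begin{split}
\langle A\chi,\varphi\rangle&=\langle h,\chi'\varphi\rangle+\sum_eb_e\bar\varphi_e\bigl(\nabla_e\chi-\bar\chi'_e\nabla_ef\bigr)\\
&\quad+\sum_e\bigl(j_e\bar\chi'_e-\tfrac14b_e\nabla_ef\,\nabla_e\chi'\bigr)\nabla_e\varphi+\sum_ej_e\bar\varphi_e\nabla_e\chi' .
\end{split}
\end{equation}
The first term is negligible. So is the second, as its summands are at most $C\sigma^{-3}\varepsilon(\nabla_ef)^2$ by the trapezoidal rule.

Let $\mathcal E$ be the set of edges that lie on a face meeting the grid or satisfy $|\nabla_ef|\ge\sigma/3$. If there is an edge of the second kind then $\varepsilon\ge\sigma/3$. Thus $\sigma^{-1}\sum_{e\in\mathcal E}\rho_e$ is negligible by~\eqref{eq:defect} and~\eqref{eq:grid}. An edge outside $\mathcal E$ that meets $\partial U$ contains a point where $f$ equals $c_{i-1}$ or $c_i$, so $\chi$ is constant and $\chi'$ vanishes on it. Hence the third term is negligible.

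In the fourth term, write $\nabla_e\chi'=\Phi''(t_e)\nabla_ef$ with $t_e\in f(e)$. If $\varepsilon\ge\sigma/3$, the last term of~\eqref{eq:defect} bounds the sum directly. Otherwise we split the sum over $B\in\cB$. The boxes meeting the grid are handled by~\eqref{eq:grid}. On boxes meeting $\Gamma_{i-1}\cup\Gamma_i$ we have $\Phi''(f)=0$. On each remaining box, $\varphi$ is constant and $\Phi''(f)$ oscillates by at most $C\sigma^{-3}\varepsilon$, so the last two terms of~\eqref{eq:defect} apply. We conclude that $\langle A\chi,\varphi\rangle$ is negligible.

Now let $\hat\psi(x,y)=\psi(\lfloor x\rfloor,\lfloor y\rfloor)$, which jumps by $\pm b_e$ across an edge $e$. By the last expression in~\eqref{eq:SA}, $\langle A\chi,\varphi\rangle$ is the sum, over the crossings of edges $e$ by the positively oriented $\partial U$, of $\bar\chi_e$ times the jump of $\hat\psi$. Each edge is crossed at most four times. Replacing $\bar\chi_e$ by the value of $\chi$ at the crossing point costs at most $C\sigma^{-1}\sum_{\mathcal E}\rho_e$, and produces
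\[
\oint_{\partial U}\chi\dd\hat\psi=-\oint_{\partial U}\hat\psi\dd\chi=\pm\Bigl(\int_I\hat\psi\dd\chi-\int_{I'}\hat\psi\dd\chi\Bigr).
\]
Since $|\hat\psi-\psi|\le C$, replacing $\hat\psi$ by $\psi$ has the same cost. This proves~\eqref{eq:conserved}.
\medskip

\noindent\underline{The curves are contours}: Along a traversing cut $I$, $\chi$ goes from $0$ to $1$. For $z\in I$, integration by parts, \eqref{eq:Young} and~\eqref{eq:cuts} give
\[
\Bigl|\int_I\psi_Q\dd\chi-\psi_Q(z)\Bigr|\le Cm\bigl((M/N)^{2/5}+\sigma^{-1}(M/N)^{\beta+2/5}\bigr)\le\frac1m,
\]
because $\beta+\frac25\ge\frac{11}{10}$. We also have $CM\sigma^{-3}\delta\le1/m$. By~\eqref{eq:conserved}, $\psi_Q$ oscillates by at most $3/m$ on the union of the traversing cuts of $G_i$. Every point of $\gamma_i$ is within $2/M$ of this union, and $\Lambda(\psi_Q)M^{-2/5}\le1/m$. Hence $\osc_{\gamma_i}\psi_Q\le C/m<m^{-1/2}$. Taking subarcs of the $\gamma_i$, we obtain a family $\cF$ of at least $N/2$ disjoint $m$-contours.
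\medskip

\noindent\underline{Contradiction}: Let $B$ be a cell and $1<t<2$. If $\gamma_i$ and $\gamma_k$ meet $B$ and $i<k$, then they meet the connected set $Q\cap\partial(tB)$, which therefore also meets $\Gamma_i$ and $\Gamma_{k-1}$. So at most $2+\sigma^{-1}\osc_{Q\cap\partial(tB)}f$ members of $\cF$ meet $B$. By~\eqref{eq:Morrey} and~\eqref{eq:slices},
\[
\int_1^2\sum_B\bigl(\osc_{Q\cap\partial(tB)}f\bigr)^2\dd t\le Cm^{1-2\beta}\,m\int[f]_l^2\dd l\le Cm^{1/2+\kappa/2}.
\]
The left-hand side of~\eqref{eq:rigid} is thus at most $Cm^2N^{-2}+C\theta^{-1}m^{1/2+\kappa/2}$. For large $m$ this contradicts the $m$-rigidity of $\psi_Q$.
\end{proof}

\section{Harnack inequality and exit times}\label{sec:regularity}
\subsection{Poincar\'e and Caccioppoli inequalities}
\begin{proposition}\label{prop:Poincare}
For every box $Q$ and every function $f$,
\begin{equation}\label{eq:Poincare}
[f]_Q^2\le C\Theta_Q^{800}D_r^{-1}\bigl(\mu_f(Q)+\|\cL f\|_{1,Q}\osc_Qf\bigr).
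\end{equation}
\end{proposition}

\begin{proof}
Write $\mathsf E(Q)$ for the last bracket. We first show that for each $\theta\in(0,1)$,
\begin{equation}\label{eq:onescale}
\Var_Qf\le\theta[f]_Q^2+C_\theta Y_Q^{800}D_r^{-1}\mathsf E(Q).
\end{equation}
Let $m$ be the smallest power of two with $m\ge Y_Q\vee m_\theta$. If $m>\sqrt r$ or $K>\sqrt r$, then $D_r\le2mK$, and~\eqref{eq:onescale} follows from the usual inequality $\Var_Qf\le C\mu_f(Q)/K$. Otherwise $\psi_Q$ is $m$-good, and~\eqref{eq:transport} holds with $h=\cL f$ and $j_e=a_e\nabla_ef$. Put
\[
s=[f]_Q,\qquad s_1=r^{-1/2}\|\cL f\|_{1,Q},\qquad s_2^2=r^{-1/2}\mu_f(Q).
\]
For $f/s$ and $\cB=\{Q\}$, the Cauchy--Schwarz inequality and $K\le\sqrt r$ give $\delta\le C(s_1/s+s_2/s+s_2^2/s^2)$. If $\Var_Qf>\theta s^2$, Proposition~\ref{prop:rigid} forces $s\le Cm^{400}(s_1+s_2)$. In that case
\[
\Var_Qf\le(s\wedge\osc_Qf)^2\le Cm^{800}(s_2^2+s_1\osc_Qf),
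\]
which proves~\eqref{eq:onescale}.

Let $\Sigma=\sum_{Q'\in\cD(Q)}(r'/r)^{1/2+\kappa/4}\Var_{Q'}f$. Since $2-2\beta=\frac12+\frac\kappa2$ and the members of $\cD(Q)$ of a given side have bounded overlap,
\[
[f]_Q^2\le\Sigma,\qquad\sum_{Q'\in\cD(Q)}(r'/r)^{1/2+\kappa/4}[f]_{Q'}^2\le C\Sigma .
\]
We sum~\eqref{eq:onescale} over $Q'\in\cD(Q)$ with these weights. Using $(r'/r)^{1/2}D_{r'}^{-1}\le D_r^{-1}$ and~\eqref{eq:Theta}, we find
\[
\Sigma\le C\theta\Sigma+C_\theta\Theta_Q^{800}D_r^{-1}\mathsf E(Q)\sum_{k\ge0}2^{-k(\kappa/4-800/\alpha)} .
\]
The series converges, and we finish by choosing $\theta$ small.
\end{proof}

\begin{lemma}\label{lem:Cacc}
If $w\colon2Q\to[0,1]$ is subharmonic in $2Q$, then
\[
D_r^{-1}\Bigl(\mu_w(Q)+\sum_{z\in Q}\cL w(z)\Bigr)+[w]_Q^2\le C\Theta_{2Q}^C .
\]
\end{lemma}

\begin{proof}
Let $w_1=w+w^2$, and put $\sfM(Q')=D_{r'}^{-1}\sum_{z\in Q'}\cL w_1(z)$ for boxes $Q'$ in the interior of $2Q$. The function $\cL(w^2)-2w\cL w$ is the sum of the squared jumps of $w$ weighted by their rates. Hence $w_1$ is subharmonic and $\mu_w(Q')+\sum_{Q'}\cL w\le D_{r'}\sfM(Q')$. By Proposition~\ref{prop:Poincare} it suffices to bound $\sfM(Q)$.

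Since $[w_1]_{Q'}\le3[w]_{Q'}$, Lemma~\ref{lem:flux} and Proposition~\ref{prop:Poincare} give $\sfM(\frac12Q')\le C\Theta_{Q'}^{401}\sfM(Q')^{1/2}$. The box $Q$ is covered by the $25$ squares $\frac12Q'$, where $Q'\in\cD(2Q)$ has side $r/2$ and center in $Q$. Repeating this, we find boxes $Q=Q_0,Q_1,\dots$ in $\cD(2Q)$ with sides $2^{-i}r$, all in the interior of $2Q$, such that
\[
\sfM(Q_i)\le C(2^i\Theta_{2Q})^{401}\,\sfM(Q_{i+1})^{1/2}.
\]
We stop when the side is at most $16$, where $\sfM\le C$ trivially. Iterating gives $\sfM(Q)\le C\Theta_{2Q}^{802}$.
\end{proof}

\subsection{Harnack inequality}
The next proof is a planar form of De Giorgi's argument on intermediate values.

\begin{proposition}\label{prop:Harnack}
If $r\ge C\Theta_{2Q}^C$, then every $u\ge0$ that is harmonic in $2Q$ satisfies
\[
\max_{\frac12Q}u\le\exp\bigl\{C\Theta_{2Q}^C\bigr\}\min_{\frac12Q}u .
\]
\end{proposition}

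\begin{proof}
Write $\Theta=\Theta_{2Q}$. Suppose that the maximum is $1$ and the minimum is at most $2^{-k-1}$. By Lemma~\ref{lem:max} there are lattice paths from $\frac12Q$ to $\partial Q$ on which $u\ge1$ and $u\le2^{-k-1}$, respectively. For $0\le i\le k$, define $w_i=(1-2^iu)_+$ on the vertices. It is subharmonic, so $[w_i]_Q\le C\Theta^C$ by Lemma~\ref{lem:Cacc}. Its extension takes the values $0$ and $\frac12$ on $\partial(tQ)$ for every $t\in(\frac12,1)$. By~\eqref{eq:slices} and~\eqref{eq:Morrey}, the set $\{\frac18\le w_i\le\frac38\}$ therefore meets at least $c\Theta^{-C}r^2$ faces of $Q$. By~\eqref{eq:slices}, $w_i$ oscillates by more than $\frac1{10}$ on at most $C\Theta^Cr^{2-2\beta}$ faces. Under our assumption on $r$, there remain at least $c\Theta^{-C}r^2$ vertices of $Q$ with $0<w_i<\frac12$, that is, with $2^{-i-1}<u<2^{-i}$. These sets are disjoint for different $i$, and so $k\le C\Theta^C$.
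\end{proof}

For $r\ge2^{k+3}$, let $\cB_k(Q)$ be the partition of $Q$ into $4^k$ equal boxes. We call $Q$ \emph{$(L,k)$-regular} if for every $B\in\cB_k(Q)$, at least half of the boxes $2^iB$, $0\le i<k$, satisfy $\Theta_{2^iB}\le L$.

\begin{lemma}\label{lem:regular}
\begin{enumerate}[leftmargin=24pt,label=\textup{(\roman*)}]
\item If $Q$ is $(L,k)$-regular, $2^{-k}r\ge C_L$ and $u$ is harmonic in $2Q$, then $\osc_Bu\le C2^{-c_Lk}\osc_{\frac32Q}u$ for all $B\in\cB_k(Q)$.
\item For every $\epsilon\in(0,1)$ there is $L$ such that, for all $k$ and any $N\ge1$ boxes with distinct sides at least $2^{k+3}$, the probability that none of them is $(L,k)$-regular is at most $\epsilon^{N\vee k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $\Theta_{2^iB}\le L$, Proposition~\ref{prop:Harnack} reduces the oscillation by a factor $1-c_L$ from $2^iB$ to $2^{i-2}B$. Using the indices of one parity gives (i).

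For (ii), select $q=\lceil N/k\rceil$ of the boxes whose sides differ by factors of at least $2^k$. If none is regular, choose in each of them a box $B$ and at least $k/2$ indices that violate the definition. There are at most $8^{kq}$ choices, and the resulting boxes have distinct sides. Apply Proposition~\ref{prop:good}\,(ii) with $(\epsilon/8)^2$.
\end{proof}

\subsection{Exit times}
Let $\tau_Q$ be the exit time from the interior of $Q$.

\begin{proposition}\label{prop:exit}
Let $K=1$. For every box $Q$,
\begin{equation}\label{eq:exit-upper}
\max_zE^\omega_z[\tau_Q]\le C\Theta_Q^Cr^{3/2}.
\end{equation}
For all $p>0$ and $t\ge1$,
\begin{equation}\label{eq:moment-upper}
\E E_0^\omega\Bigl[\sup_{s\le t}|X_s|^p\Bigr]\le C_pt^{2p/3}.
\end{equation}
\end{proposition}

\begin{proof}
Let $f(z)=E^\omega_z[\tau_Q]$, and let $T(Q)$ be its maximum, attained at $z_0$. Since $\cL f=-1$ inside $Q$, we have $\mu_f(Q)\le r^2T(Q)$, and Proposition~\ref{prop:Poincare} gives $[f]_Q^2\le C\Theta_Q^{800}r^{3/2}T(Q)$. Choose $Q'\in\cD(Q)$ of side $r/2$ that contains $z_0$ at distance at least $r/8$ from $\partial Q'\setminus\partial Q$. Apply Lemma~\ref{lem:max} to $f-E^\omega_\cdot[\tau_{Q'}]$, which is harmonic in $Q'$. We get a path from $z_0$ to $\partial Q'$ on which $f\ge T(Q)-T(Q')$. If this number is positive, the path avoids $\partial Q$ and so has diameter at least $r/8$. Applying~\eqref{eq:Morrey} on the segments $l$ that meet it, we find $T(Q)-T(Q')\le C[f]_Q$. Therefore
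\[
T(Q)^{1/2}\le T(Q')^{1/2}+C\Theta_Q^{400}r^{3/4},
\]
and~\eqref{eq:exit-upper} follows by iteration, since $400/\alpha<3/4$.

Next, $w(z)=E^\omega_z[e^{-\lambda\tau_{2Q}}]$ solves $\cL w=\lambda w$ in $2Q$. Lemma~\ref{lem:Cacc} shows that both $\lambda r^{-1/2}\sum_Qw$ and $[w]_Q$ are at most $C\Theta_{2Q}^C$. By~\eqref{eq:sup}, there is thus a constant $C_1$ such that $w\le\frac12$ on $\frac12Q$ whenever $\lambda\ge C_1\Theta_{2Q}^{C_1}r^{-3/2}$. Take $r$ comparable to $t^{2/3}$. Let $\Theta^{(k)}$ be the maximum of $\Theta_{2Q}$ over the boxes $Q$ of side $r$ centered in $\frac r2\Z^2\cap[-3kr,3kr]^2$. The strong Markov property at $k$ successive exit times yields
\[
P^\omega_0\Bigl(\sup_{s\le t}|X_s|_\infty>2kr\Bigr)\le2^{-k}\exp\bigl\{C(\Theta^{(k)})^{C_1}\bigr\}.
\]
By Proposition~\ref{prop:good}\,(i), $(\Theta^{(k)})^{C_1}\le\sqrt k$ except with probability $C_pk^{-p}$, for every $p$. This proves~\eqref{eq:moment-upper}.
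\end{proof}

\section{Insensitivity to the conductances}\label{sec:forget}
For two functions $u,v$ and a box or face $B$, let $\sfH(B)=\sqrt{\mu_u(B)\mu_v(B)}$. By the Cauchy--Schwarz inequality, the sum of $\sfH$ over a partition does not increase under refinement. The following lemma gives a strict decrease.

\begin{lemma}\label{lem:contract}
For every $L\ge1$ there are $k$ and $\eta\in(0,1)$ with the following property. Let $Q$ be $(L,k)$-regular, with $\Theta_{2Q}\le L$ and $r\ge\eta^{-4}K^2$. Suppose that
\begin{equation}\label{eq:doubling}
\mu_u(2Q)\le L\mu_u(\tfrac14Q),\qquad r^2K^{-1}\|\cL u\|_{2,2Q}^2\le\eta^2\mu_u(\tfrac14Q),
\end{equation}
and that $v$ satisfies the same conditions with $\cL^*$ in place of $\cL$. Then
\begin{equation}\label{eq:contract}
\sum_{B\in\cB_k(Q)}\sfH(B)\le(1-\eta^2)\sfH(Q).
\end{equation}
\end{lemma}

\begin{proof}
In this proof the constants may depend on $L$. We may normalize $\mu_u(Q)=\mu_v(Q)=\sqrt r$. If~\eqref{eq:contract} fails, then $\sum_B(\mu_u(B)^{1/2}-\mu_v(B)^{1/2})^2\le2\eta^2\sqrt r$, and hence $\sum_B|\mu_u(B)-\mu_v(B)|\le3\eta\sqrt r$.

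Let $u_0$ be harmonic in $2Q$ and equal to $u$ off its interior. For $w=u-u_0$ we have
\[
\mu_w(2Q)=-\langle w,\cL u\rangle\le CrK^{-1/2}\mu_w(2Q)^{1/2}\|\cL u\|_{2,2Q},
\]
so that $\mu_w(2Q)\le C\eta^2\sqrt r$. Define $v_0$ in the same way with $\cL^*$. For small $\eta$,
\begin{equation}\label{eq:equal}
\sum_{B\in\cB_k(Q)}|\mu_{u_0}(B)-\mu_{v_0}(B)|\le C\eta\sqrt r,\qquad\mu_{u_0}(\tfrac14Q)\ge\frac{\sqrt r}{2L}.
\end{equation}
Proposition~\ref{prop:Poincare} gives $[u_0]_{2Q}\le C$. Applying~\eqref{eq:sup} in $2Q$ to the distance of $u_0$ from its mean, and then Lemma~\ref{lem:regular}\,(i), we get $\osc_Bu_0\le C2^{-ck}$ for all $B\in\cB_k(Q)$. The same bounds hold for $v_0$.

Let $f=u_0\pm v_0$. Since $Au_0=-Su_0$ and $Av_0=Sv_0$ in $Q$, equation~\eqref{eq:transport} holds with $h=0$ and $j_e=a_e\nabla_e(u_0\mp v_0)$. For either sign,
\[
j_e\nabla_ef=a_e(\nabla_eu_0)^2-a_e(\nabla_ev_0)^2 .
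\]
With $\cB=\cB_k(Q)$, we therefore get from~\eqref{eq:equal}
\[
\delta\le C\bigl((K/\sqrt r)^{1/2}+\eta+2^{-ck}\bigr)\le C(\eta+2^{-ck}).
\]
We also have $[f]_Q\le C$ and $Y_Q\le2L$. Given $\theta$, fix $m\ge m_\theta\vee2L$, then take $k$ large and finally $\eta$ small, which also makes $r$ large. Proposition~\ref{prop:rigid}, applied to $f/C$, gives $\Var_Q(u_0\pm v_0)\le C\theta$, and hence $\Var_Qu_0\le C\theta$. By~\eqref{eq:sup}, $\osc_{\frac12Q}u_0\le C\theta^c$. Then Lemma~\ref{lem:Cacc} yields $\mu_{u_0}(\frac14Q)\le C\theta^c\sqrt r$. For small $\theta$ this contradicts~\eqref{eq:equal}.
\end{proof}

We now take the periodic environment of Theorem~\ref{thm:forget}. We identify functions on $\T_n=(\Z/n\Z)^2$ with periodic functions on $\Z^2$. Inside a square of side less than $n$ the environment has its original law, so all the previous estimates apply there.

\begin{proposition}\label{prop:singular}
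Let $\nu=K/\sqrt n\le1$. Except on an event of probability $C\nu^{1/2}$, all $u,v$ on $\T_n$ with
\[
\mu_u(\T_n)\vee\mu_v(\T_n)\le\sqrt n,\qquad\|\cL u\|_2^2\vee\|\cL^*v\|_2^2\le1/n
\]
satisfy $\sum_ea_e|\nabla_eu||\nabla_ev|\le C\nu^c\sqrt n$.
\end{proposition}

\begin{proof}
It suffices to bound $\sum_F\sfH(F)$ over the faces $F$ of $[0,n]^2$, and we may assume that $\nu$ is small. By a \emph{scale} we mean a power of two $r\in[\nu^{3/2}n,\nu n]$. There are $N=\frac12\log_2(1/\nu)+O(1)$ scales, and each satisfies $r\ge\nu^{-1/2}K^2$. Let $F(t)$ be the $t$-neighborhood of $F$ in the maximum norm.
\medskip

\noindent\underline{Exceptional faces}: Call $F$ exceptional for $u$ if for some scale $r$,
\[
\mu_u(F(r/64))<\nu^4\sqrt n+\nu^{-1/2}r^2K^{-1}\|\cL u\|_{2,F(2r)}^2 .
\]
Tile the plane by boxes of side $r/64$. The tile containing $F$ lies in $F(r/64)$. Summing over tiles, we see that the faces that are exceptional at scale $r$ carry $\mu_u$-mass at most
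\[
C(n/r)^2\nu^4\sqrt n+C\nu^{-1/2}r^2/(Kn)\le C\nu^{1/2}\sqrt n .
\]
Exceptional faces for $v$ are defined and treated in the same way, using $\cL^*$. By the Cauchy--Schwarz inequality, all exceptional faces together contribute at most $C\nu^{1/5}\sqrt n$ to $\sum_F\sfH(F)$.
\medskip

\noindent\underline{Usable scales}: Fix $2^J\ge n$ and consider the $25$ systems of dyadic squares translated by $\lfloor2^Jw/5\rfloor$, $w\in\{0,\dots,4\}^2$. Since $2$ is invertible modulo $5$, for each $F$ and each scale $r$ some system contains a box $Q_r(F)$ of side $r$ whose center is within $r/10+1$ of that of $F$ in the maximum norm. Then
\[
F(r/64)\subset\tfrac14Q_r(F),\qquad 2Q_r(F)\subset F(2r).
\]
The sequence $(Q_r(F))_r$ takes at most $C\nu^{-3}25^N\le C^N$ values as $F$ varies. We apply Proposition~\ref{prop:good}\,(ii) and Lemma~\ref{lem:regular}\,(ii), with a union bound over these sequences and over sets of scales. It shows that for a large constant $L$ and any fixed $k$, the following holds except with probability $2^{-N}$: for every $F$, there are at most $N/4$ scales at which $\Theta_{2Q_r(F)}>L$ or $Q_r(F)$ is not $(L,k)$-regular.

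If $F$ is not exceptional, the product over all scales of the ratios $\mu_u(F(2r))/\mu_u(F(r/64))$ telescopes and is at most $\nu^{-28}$. For a large constant $L$, at most $N/8$ of these ratios exceed $L$, and likewise for $v$. Fix such an $L$, and take $k$ and $\eta$ from Lemma~\ref{lem:contract}. For small $\nu$, the remaining assumptions of that lemma hold at all scales. Thus for every non-exceptional $F$, at least $N/2$ of the boxes $Q_r(F)$ satisfy~\eqref{eq:contract}.
\medskip

\noindent\underline{Iteration}: Divide the boxes whose sides are scales into $25k$ classes, according to their system and the residue of $\log_2r$ modulo $k$. For a given class, let $q(F)$ be the number of its boxes that contain $F$ and satisfy~\eqref{eq:contract}. Refining step by step, from the largest boxes of the class down to the faces, we get
\[
\sum_F(1-\eta^2)^{-q(F)}\sfH(F)\le C\sqrt n .
\]
Every non-exceptional face has $q(F)\ge N/(50k)$ for some class. These faces therefore contribute at most $Ck(1-\eta^2)^{N/(50k)}\sqrt n\le C\nu^c\sqrt n$.
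\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forget}]
Let $\|f\|_2=\|g\|_2=n$, and put $u=R_Kf$ and $v=R_K^*g$. The identity $\lambda\|u\|_2^2+n^{3/2}\mu_u(\T_n)=\langle f,u\rangle$ gives $\mu_u(\T_n)\le\sqrt n/\lambda$ and $\|\cL_Ku\|_2^2\le4/n$, and similarly for $v$. Moreover
\[
n^{-2}\,\partial_K\langle R_Kf,g\rangle=-n^{-1/2}\sum_e\nabla_eu\,\nabla_ev .
\]
Hence $\|\partial_KR_K\|\le C_\lambda/K$ always, and Proposition~\ref{prop:singular} yields
\[
\E\bigl[\|\partial_KR_K\|\bigr]\le C_\lambda K^{-1}(K/\sqrt n)^c .
\]
The theorem follows by integrating in $K$.
\end{proof}

\section{Scaling limit}\label{sec:limit}
From now on $\cL$ is again the original generator. By the Skorokhod representation theorem, we can take one copy of the environment for each $n$, on a common probability space, in such a way that $\psi_n\to\Psi$ locally uniformly, almost surely. We prove convergence in probability under this coupling, and suppress the dependence of $\omega$ on $n$.

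Fix an even integer $\ell$, and let $\T=(\R/\ell\Z)^2$. Repeat the lines with index in $(-\ell n/2,\ell n/2]$ periodically. We regard $R^{(n)}_\lambda=(\lambda-n^{3/2}\cL)^{-1}$ for this environment as an operator on $C(\T)$, by restriction to $n^{-1}\Z^2$ and interpolation.

\begin{lemma}\label{lem:resolvent}
For $\lambda>0$ and $f\in C(\T)$, the function $R^{(n)}_\lambda f$ converges uniformly in probability. The limit is a function of $\Psi$ that does not depend on the law in~\eqref{eq:ass}.
\end{lemma}

\begin{proof}
First fix $\nu>0$ and let $u_n=(\lambda-n^{3/2}\cL_{\nu\sqrt n})^{-1}f$. By the energy identity, $u_n$ is bounded in $H^1(\T)$. The rescaled periodized stream function converges uniformly to $\bar b_1y-\bar b_2x+\Psi_0(x,y)$, where $\bar b\in\R^2$ and $\Psi_0\in C(\T)$ are determined by $\Psi$. Test the equation with a smooth $\varphi$, and sum by parts in the term containing the periodic part of the stream function. We find that every weak limit point $u$ satisfies
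\[
\int_\T\Bigl(\lambda u\varphi+\nu\nabla u\cdot\nabla\varphi+u\,\bar b\cdot\nabla\varphi+\Psi_0(\partial_xu\,\partial_y\varphi-\partial_yu\,\partial_x\varphi)\Bigr)=\int_\T f\varphi .
\]
The last two terms on the left define a bounded antisymmetric form on $H^1(\T)$, so this equation has a unique solution $u^\nu$. Thus $u_n\to u^\nu$ in $L^2(\T)$ almost surely. By Theorem~\ref{thm:forget} with period $\ell n$,
\[
\E\bigl[\|R^{(n)}_\lambda f-u_n\|_{L^2(\T)}\bigr]\le C_{\lambda,\ell}\,\nu^c\|f\|_\infty .
\]
It follows that $R^{(n)}_\lambda f$ converges in $L^2(\T)$, in probability, to $\lim_{\nu\to0}u^\nu$.

It remains to prove asymptotic equicontinuity in probability. Cover the period by boxes $Q$ with side comparable to $\rho n$, where $\rho$ is small. By~\eqref{eq:exit-upper}, $R^{(n)}_\lambda f$ differs in $2Q$ from the harmonic function with the same boundary values by at most $C\Theta_{2Q}^C\rho^{3/2}\|f\|_\infty$. By Proposition~\ref{prop:good}\,(i), the maximum of this bound over $Q$ tends to zero in probability as $\rho\to0$, uniformly in $n$. For fixed $\rho$, Lemma~\ref{lem:regular} shows that with probability at least $1-C_{\rho,\ell}2^{-k}$, all these harmonic functions oscillate by at most $C_\lambda2^{-ck}\|f\|_\infty$ on each $B\in\cB_k(Q)$, once $n$ is large. This completes the proof.
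\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:limit} and~\ref{thm:moments}]
The counting measure is invariant for the walk, so $X$ has stationary increments under the annealed law. Together with~\eqref{eq:moment-upper}, this shows that the annealed laws of $X^{(n)}$ are tight. By Kolmogorov's criterion, their limit points are carried by paths that are locally H\"older continuous of every order less than $2/3$. In particular the quenched laws $\Pi_n=P^\omega_0(X^{(n)}\in\cdot)$ are tight as random measures.

For $\lambda_i>0$ and $f_i\in C_c(\R^2)$, consider the bounded continuous functional
\[
F(Z)=\int_{(0,\infty)^k}\prod_{i=1}^ke^{-\lambda_is_i}f_i(Z_{s_1+\dots+s_i})\dd s_1\cdots\dd s_k .
\]
In the periodized environment with $\ell$ large, its quenched expectation, with the $f_i$ also periodized, is
\[
R^{(n)}_{\lambda_1}\bigl(f_1R^{(n)}_{\lambda_2}(f_2\cdots R^{(n)}_{\lambda_k}f_k)\bigr)(0).
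\]
This converges in probability by Lemma~\ref{lem:resolvent}, since the $\lambda R^{(n)}_\lambda$ are contractions on the separable space $C(\T)$. The periodized and the original walks agree until they leave $(-\ell n/2,\ell n/2)^2$. By~\eqref{eq:moment-upper}, the difference between the last display and $\Pi_n(F)$ therefore tends to zero in $L^1(\P)$ as $\ell\to\infty$, uniformly in $n$. Hence $\Pi_n(F)$ converges in probability to a function of $\Psi$ that does not depend on the law in~\eqref{eq:ass}. Countably many such $F$ determine a probability measure on continuous paths. By tightness, $\Pi_n$ converges in probability to a measurable function $\mathbf P^\Psi$ of $\Psi$. This proves~\eqref{eq:limit} and the annealed convergence.

The limit $Z$ inherits stationary increments from $X$. Comparing $n$ with $\lfloor sn\rfloor$ shows that $(s^{-1}Z_{s^{3/2}t})_t$ has the same law as $Z$ for every $s>0$. By~\eqref{eq:exit-upper} and Markov's inequality, $Z$ is almost surely unbounded, and hence $Z_1$ is not identically zero. Finally, $t^{-2/3}X_t$ converges in law to $Z_1$, and~\eqref{eq:moment-upper} provides uniform integrability. This gives Theorem~\ref{thm:moments}, with $\mathsf c_p$ the $p$-th moment of $|Z_1|$. The absence of atoms is proved at the end of the next section.
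\end{proof}

\section{Asymptotics of the Green function}\label{sec:Green}
\begin{proof}[Proof of Theorem~\ref{thm:Green}]
We first control the contribution of large times. Let $Q_j$ be the box centered at the origin with side $r_j=2^{\lceil\log_2n\rceil+j}$. Let $g_j(z)$ be the expected time spent at $z$ before $\tau_{Q_j}$ under $P^\omega_0$. The function $g_{j+1}-g_j$ is non-negative and $\cL^*$-harmonic in $Q_j$. By~\eqref{eq:exit-upper} its total mass is at most $C\Theta_{Q_{j+1}}^Cr_j^{3/2}$.

Fix a sufficiently small $\epsilon>0$. By Proposition~\ref{prop:good}\,(i), the event
\[
\Omega_L=\{\Theta_{Q_j}\le L(1+j)^\epsilon\text{ for all }j\ge0\}
\]
has probability tending to one as $L\to\infty$, uniformly in $n$. On $\Omega_L$ and for large $n$, Proposition~\ref{prop:Harnack} applies in every $Q_j$, with a constant at most $\exp\{C_L\sqrt{1+j}\}$. Thus $g_{j+1}-g_j\le C_L2^{-j/4}n^{-1/2}$ on $\frac14Q_j$, and summing over $j$ gives
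\begin{equation}\label{eq:Green-tail}
n^{1/2}\bigl(g^\omega(0,z)-g_j(z)\bigr)\le C_L2^{-j/4}\quad\text{for }z\in\tfrac14Q_j .
\end{equation}
By~\eqref{eq:exit-upper} and the Markov property, we also have on $\Omega_L$
\[
E^\omega_0\bigl[(n^{-3/2}\tau_{Q_j}-T)_+\bigr]\le C_{L,j}/T .
\]
Consequently, for $\varphi\in C_c(\R^2)$, the expectation $E^\omega_0[\int_T^\infty|\varphi(X^{(n)}_t)|\dd t]$ tends to zero in probability as $n\to\infty$ and then $T\to\infty$. Combining this with the convergence of $\Pi_n$, we obtain
\begin{equation}\label{eq:Green-weak}
n^{-2}\sum_zn^{1/2}g^\omega(0,z)\varphi(z/n)\longrightarrow\mathbf E^\Psi\Bigl[\int_0^\infty\varphi(Z_t)\dd t\Bigr]
\end{equation}
in probability, and the limit is finite.

The function $g^\omega(0,\cdot)$ is $\cL^*$-harmonic away from the origin. Fix a closed annulus around the origin. By Proposition~\ref{prop:Harnack} along a finite chain of boxes, the ratio between the maximum and the minimum of $n^{1/2}g^\omega(0,\lfloor n\,\cdot\rfloor)$ on it is bounded in probability as $n\to\infty$. By~\eqref{eq:Green-weak}, so is the maximum. By Lemma~\ref{lem:regular}, these functions are asymptotically equicontinuous in probability. They therefore converge, locally uniformly on $\R^2\setminus\{0\}$, to a continuous density $\mathbf g^\Psi$ of the measure in~\eqref{eq:Green-weak}. The bound on the ratio shows that $\mathbf g^\Psi$ is either positive everywhere or identically zero. The latter is impossible because $Z$ leaves the origin.
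\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:limit}]
Almost surely, any atom of $\mathbf P^\Psi$ would be a non-constant path that is locally H\"older continuous of order $3/5$. The range of such a path has zero area, and the path spends positive time away from the origin. The expected occupation measure would then have a singular part on $\R^2\setminus\{0\}$, contrary to Theorem~\ref{thm:Green}.
\end{proof}

\end{document}
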